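# The exact threshold for the giant component of random hyperbolic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For random hyperbolic graphs with uniformly distributed points (α = 1), the existence of a giant component depends on the density parameter ν. We prove that the critical value is ν = π√2, which corresponds to average degree 8√2. We also prove that a giant component already exists at the critical value, as conjectured by Fountoulakis and Müller. The critical window has width (log n)^{-1/2}. The second largest component has order n/log² n at criticality, and we determine its order throughout the supercritical phase. The same method shows that the rainbow percolation model of Gracar and Lees has critical value exactly 2 and percolates at criticality.

## 1. Introduction

The random hyperbolic graph G(n; α, ν) of Krioukov et al. [8] has n independent vertices in a hyperbolic disc of radius R = 2 log(n/ν). Angles are uniform, and radii have density proportional to sinh(αr). Two vertices are adjacent if their distance is at most R. In the Poissonized version the number of vertices is Poisson with mean n. Write L₁ and L₂ for the sizes of the two largest components.

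### Previous results

Bode, Fountoulakis and Müller [2] showed that there is a giant component for every ν if α < 1, and for no ν if α > 1. Diel and Mitsche [3] proved that $L_1=n^{1/(2\alpha)+o(1)}$ for α > 1. Kiwi and Mitsche [7] proved that $L_2=\Theta((\log n)^{1/(1-\alpha)})$ for 1/2 < α < 1.

The phase transition itself takes place on the line α = 1, where the average degree tends to 8ν/π. Fountoulakis and Müller [4, Theorem 1.(i)–(iii) of their main result] proved that L₁/n converges in probability to a constant ϱ(α, ν), and L₂/n to 0, for all α and ν. They showed that there is a critical value $\nu_c$ with ϱ(1, ν) = 0 below it and ϱ(1, ν) > 0 above it. They conjectured that $\varrho(1,\nu_c)>0$.

The bounds from [2] are $\pi/8\le\nu_c\le20\pi$. For α = 1 it is also known that $L_2=\Omega(n^b)$ for some b > 0 [7].

### New results

**Theorem 1.** We have $\nu_c=\pi\sqrt2$ and $\varrho(1,\nu_c)>0$. Thus G(n; 1, ν) has a giant component if and only if $\nu\ge\pi\sqrt2$, and the phase transition is discontinuous.

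To describe the component sizes, let E(λ, ζ) be the lowest eigenvalue on L²(ℝ) of

$$H_{\lambda,\zeta}=-\frac{d^2}{dt^2}+\Big(\lambda\cosh t-\zeta+\frac12\Big)^2-3\lambda\sinh t .$$

**Theorem 2.** Let α = 1 and let ω = ω(n) → ∞ arbitrarily slowly. In both versions of the model, the following hold asymptotically almost surely (a.a.s.).

**(a)** Let ν = ν(n) range over a compact subset of (0, ∞), and put $\varepsilon=(\pi\sqrt2-\nu)_+$. There are constants c, C > 0, depending only on the compact set, such that
$$n^{1-C\varepsilon^2}/\omega\le L_1\le\omega\,n^{1-c\varepsilon^2}.$$
In particular, L₁/n → 0 in probability if and only if ε² log n → ∞.

**(b)** If $\nu=\pi\sqrt2$, then
$$\frac{n}{\omega\log^2n}\le L_2\le\frac{\omega n}{\log^2n}.$$

**(c)** If $\nu>\pi\sqrt2$ is fixed, then
$$n^{1/(2\xi-1)}/\omega\le L_2\le\omega\,n^{1/(2\xi-1)},$$
where ξ > 1 is the unique positive solution of E(ν/π, ξ) = 0. For example, L₂ has order √n when ν = 2π.

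The proofs use a scale-invariant infinite graph. Fix γ ∈ [0, 1) and λ > 0. Take a Poisson process of vertices (x, w) ∈ ℝ × (0, ∞) with intensity $\lambda w^{-2}\,dx\,dw$. We call x the *position* and w the *weight*. Join two vertices if

$$|x-x'|<K(w,w'):=\min(w,w')^{1-\gamma}\max(w,w')^{\gamma}.$$

Let Γ be the subgraph induced by the vertices of weight greater than 1. This is the one-dimensional age-dependent random connection model with indicator profile.

For γ = 1/2 and λ = ν/π, Γ is the local approximation of G(n; 1, ν) introduced in [4]. For γ = 0 it is the *rainbow percolation* of Gracar and Lees [5]. They proved that its critical value lies in [1, 31], estimated it numerically as about 2, and asked whether the percolation density jumps there.

**Theorem 3.** For every γ ∈ [0, 1) there is $\lambda_c(\gamma)\in(0,\infty)$ such that, almost surely, Γ has an infinite component if and only if $\lambda\ge\lambda_c(\gamma)$. Moreover,
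$$\lambda_c(1/2)=\sqrt2,\qquad\lambda_c(0)=2 .$$

### Method

The separation zones of [3], the walls of [7] and the certificates of [5] separate components by requiring a prescribed region to be empty. We work instead with the exact event that no edge passes over a given point. Its probability decays with an exponent ξ(λ).

We compute ξ(λ) in Section 3. For γ = 1/2 we use a Markov description of a Poisson convex hull, an idea due to Groeneboom [6].

Section 4 shows that when ξ = 1, the uncovered set survives through k scales with probability of order 1/k, like a critical branching process. A finite component needs an uncovered point at each end, and $\sum k^{-2}<\infty$. This gives percolation at criticality. The conclusion parallels the Aizenman–Newman theorem [1] for long-range percolation with independent edges, which we do not use.

We use the Mecke formula and the Harris inequality for Poisson processes [9]. The latter says that two increasing events, or two decreasing events, are positively correlated. Constants c, C > 0 may change from line to line and may depend on γ. Unless λ is declared fixed, they are uniform for λ in compact subsets of (0, ∞). The symbol ≍ denotes equality up to such constants.

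## 2. The crossing exponent

The law of the graph on all weights w > 0 is invariant under translations and under the dilations (x, w) ↦ (tx, tw). Let Γ(a, b] be the subgraph induced by the weights in (a, b].

An edge *covers* the closed interval between the positions of its endpoints. Define

$$F(a,b)=\{x\in\mathbb R:\text{no edge of }\Gamma(a,b]\text{ covers }x\}.$$

This set shrinks when vertices are added. Edges of Γ(a, b] have length less than b. Hence F(a, b) ∩ I depends only on the vertices with weight in (a, b] at distance less than b from I.

For a compact interval I, define the *shield*

$$S(I,\ell)=\{(x,w):w>\ell,\ \operatorname{dist}(x,I)\le K(\ell,w)\}.$$

Its intensity mass is λ|I|/ℓ + 2λ/(1−γ). If the shield is empty, then:

- no vertex of weight greater than ℓ has its position in I;
- no edge between a weight at most ℓ and a weight greater than ℓ covers a point of I.

Put p(L) = P(0 ∈ F(1, L)).

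**Lemma 4.** There is a continuous increasing bijection λ ↦ ξ(λ) of (0, ∞) such that
$$L^{-\xi}\le p(L)\le e^{2\lambda/(1-\gamma)}L^{-\xi}\qquad(L\ge1).\tag{1}$$

*Proof.* We have
$$e^{-2\lambda/(1-\gamma)}p(L)p(L')\le p(LL')\le p(L)p(L').$$
The upper bound follows from independence and scaling. The lower bound is the Harris inequality for three decreasing events: 0 ∈ F(1, L), 0 ∈ F(L, LL′), and S({0}, L) is empty. Since p is positive and monotone, Fekete's lemma gives (1). As p(2) < 1, we have ξ > 0.

Each p(L) is continuous in λ and tends to 1 as λ ↓ 0. By (1), ξ is a locally uniform limit of continuous functions, and ξ(0+) = 0. Superposing two independent processes gives ξ(λ+λ′) ≥ ξ(λ) + ξ(λ′). So ξ is strictly increasing and unbounded. ∎

## 3. Computing the exponent

In this section we use vertices of all positive weights. A vertex is *left* or *right* according to the sign of its position.

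**Proposition 5.** Let γ = 1/2. Then ξ(λ) is the unique ζ > 0 with E(λ, ζ) = 0. Moreover,
$$\xi(\sqrt2)=1,\qquad \xi(2)=3/2,\qquad |\xi(\lambda)-1|\asymp|\lambda-\sqrt2|.$$

*Proof.* **Step 1: integrating out the left vertices.** Give right vertices the coordinates (x, a), where $a=\sqrt w$. Their intensity is $2\lambda a^{-3}\,dx\,da$. For τ > 0 put

$$f(\tau)=\max_{(x,a)}(a-\tau x).$$

For y > 0, the region {a > y + τx} has mass λ/(τy). Hence, almost surely, f is finite, positive, decreasing, convex and locally piecewise linear. Let a(τ) be the a-coordinate of the maximizer. Then a(τ) = f(τ) − τf′(τ) almost everywhere.

A left vertex with position −x′ and weight $\tau^{-2}$ has a right neighbour exactly when x′ < f(τ)/τ. In these coordinates the left vertices have intensity 2λτ dτ dx′. So the probability that no left vertex with weight in (1, T²] has a right neighbour is

$$Z(T)=\mathbf E\exp\Big(-2\lambda\int_{1/T}^1f(\tau)\,d\tau\Big).$$

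Clearly Z(T) ≤ p(T²). The Harris inequality with the shields S({0}, 1) and S({0}, T²) gives Z(T) ≥ c p(T²).

Integration by parts gives
$$\int_{1/T}^1a(\tau)\,d\tau=2\int_{1/T}^1f(\tau)\,d\tau-f(1)+\frac{f(1/T)}T.$$
Since f decreases, for T ≥ 2 this lies between $2\int_{1/T}^{1/2}f$ and $2\int_{1/(2T)}^1f$. Define

$$X_t=\frac{e^t}{a(e^{-t})},\qquad A_t=\exp\Big(-\lambda\int_0^t\frac{ds}{X_s}\Big)=\exp\Big(-\lambda\int_{e^{-t}}^1a(\tau)\,d\tau\Big).$$

By scaling, $Z(2e^t)\le\mathbf EA_t\le Z(e^t/2)$ for t ≥ log 2. Therefore

$$\mathbf EA_t\asymp e^{-2\xi t}.\tag{2}$$

**Step 2: X is a Markov process.** Condition on the maximizer (x, a) at τ = 1. By the Mecke formula, the vertices to its right form a Poisson process in the region below the supporting line of slope 1.

As τ decreases, the supporting line rotates about (x, a) until it meets another vertex, which becomes the maximizer. The region to the right of that vertex and below the new line has not been inspected. It again contains a Poisson process, and the procedure repeats.

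Parametrize a possible next vertex (x′, a′), with x′ > x and a′ > a, by
$$\sigma=\frac{a'-a}{x'-x},\qquad b=\frac a{a'}\in(0,1).$$
Its intensity becomes
$$2\lambda a'^{-3}(a'-a)\,da'\,\frac{d\sigma}{\sigma^2}=2\lambda(1-b)\,db\,\frac{d\sigma}{a\sigma^2}.$$

Now put $\sigma=e^{-t}$. Between jumps $dX_t=X_t\,dt$, and X jumps from z to bz at rate 2λz(1−b) db. There is no explosion, since $X_t\le e^tX_0$. The generator is

$$\mathcal Lh(z)=zh'(z)+2\lambda z\int_0^1(1-b)h(bz)\,db-\lambda zh(z).$$

**Step 3: a criterion.** Let ζ > 0. Suppose that G solves

$$z^2G''+\big((2\zeta-2)z-\lambda(z^2+1)\big)G'+(2\lambda z-2\zeta+2)G=0\tag{3}$$

on (0, ∞), and that G and h = G″ satisfy

$$G(0+)=G'(0+)=0,\qquad c_1e^{-\lambda/z}\le h(z)\le C_1\tag{4}$$

for some c₁, C₁ > 0. We claim that ξ = ζ.

Differentiating (3) gives

$$z^2h'+\big(2\zeta z-\lambda(z^2+1)\big)h+2\lambda G=0.\tag{5}$$

By Taylor's formula, $\int_0^1(1-b)h(bz)\,db=G(z)/z^2$. So (5) says that
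$$\mathcal Lh-\frac\lambda z h=-2\zeta h.$$
Thus $e^{2\zeta t}A_th(X_t)$ is a local martingale. It is bounded on bounded time intervals, so

$$\mathbf E[A_th(X_t)]=e^{-2\zeta t}\,\mathbf Eh(X_0).$$

Since h is bounded, (2) gives ξ ≤ ζ.

For the reverse inequality, fix s > 0 and put $\vartheta=1-e^{-s}$. Since $X_{t+u}\le e^uX_t$ and $A_t\le1$,

$$A_{t+s}\le A_te^{-\lambda\vartheta/X_t}\le\big(A_th(X_t)/c_1\big)^{\vartheta}.$$

Jensen's inequality and (2) give ξ ≥ ϑζ. Letting s → ∞ proves the claim.

**Step 4: explicit solutions.** Take ζ = 1 and $G(z)=z^2e^{-\lambda/z}$. Then

$$G'=(2z+\lambda)e^{-\lambda/z},\qquad h=\Big(2+\frac{2\lambda}z+\frac{\lambda^2}{z^2}\Big)e^{-\lambda/z}.$$

Condition (4) holds, and the left side of (3) equals

$$(2-\lambda^2)\,z^2e^{-\lambda/z}.$$

Hence **ξ(√2) = 1**.

For λ = 2 and ζ = 3/2, the function $G=(2z^2+z)e^{-2/z}$ solves (3). It has $h=(4+8/z+8/z^2+4/z^3)e^{-2/z}$, so (4) holds and ξ(2) = 3/2.

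**Step 5: general λ.** The substitution

$$G(e^t)=e^{\lambda\sinh t-(\zeta-3/2)t}\,\psi(t)\tag{6}$$

transforms (3) into $H_{\lambda,\zeta}\psi=0$.

The potential of $H_{\lambda,\zeta}$ tends to +∞ at both ends. So its lowest eigenvalue is simple and has a positive normalized eigenfunction ψ. Both the eigenvalue and ψ ∈ L² depend continuously on (λ, ζ).

For $\varphi(t)=e^{(\zeta+1/2)t-\lambda\cosh t}$, direct differentiation gives
$$H_{\lambda,\zeta}\varphi=\big(\lambda^2-2\zeta-2\lambda(\zeta-1)e^{-t}\big)\varphi.$$
Taking the inner product with ψ, we get

$$E(\lambda,\zeta)=\lambda^2-2\zeta-2\lambda(\zeta-1)Q,\qquad Q=\frac{\int e^{-t}\varphi\psi}{\int\varphi\psi}>0.\tag{7}$$

This is positive at ζ = 0 and negative at ζ = 1 + λ². So E(λ, ·) has a positive zero.

Take any such zero ζ and define G > 0 by (6). Equation (3) has irregular singularities of rank one at 0 and ∞. The standard theory [10, Chapter 7, §§1–2] gives bases of solutions with differentiable asymptotic expansions. Their leading terms are

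$$z^2\ \text{ and }\ z^{-2\zeta}e^{\lambda z}\quad(z\to\infty),\qquad z^{4-2\zeta}e^{-\lambda/z}\ \text{ and }\ 1\quad(z\to0).$$

Since ψ ∈ L², at each end G is a positive multiple of the first solution. So h = G″ has a finite positive limit at ∞. At 0 we have G(0+) = G′(0+) = 0, and h is asymptotic to a positive multiple of $z^{-2\zeta}e^{-\lambda/z}$.

By (5),
$$\big(z^{2\zeta}e^{-\lambda z+\lambda/z}h\big)'=-2\lambda z^{2\zeta-2}e^{-\lambda z+\lambda/z}G<0.$$
The function being differentiated tends to 0 at ∞, so h > 0 everywhere. Thus (4) holds, and ζ = ξ. This also shows that the positive zero is unique.

Finally, (7) gives
$$\lambda^2-2=2(\xi-1)(1+\lambda Q).$$
Since Q is continuous, |ξ − 1| ≍ |λ − √2|. ∎

**Proposition 6.** Let γ = 0 and λ = m(m+1), where m > 0. Then ξ(λ) = m². In particular, ξ(2) = 1.

*Proof.* A vertex at distance x from 0 has *reach* r = w − x. A left vertex (x, r) and a right vertex (x′, r′) are adjacent exactly when x < r′ and x′ < r. On each side, the vertices of positive reach have intensity $\lambda(x+r)^{-2}\,dx\,dr$.

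Let ρ(y) ∈ (0, ∞) be the largest reach of a left vertex with x ≤ y. Put

$$Y_t=\frac{e^t}{e^t+\rho(e^t)},\qquad A_t=\exp\Big(-\lambda\int_0^t(1-Y_s)\,ds\Big).$$

Up to null sets, a right vertex has a left neighbour exactly when x′ < ρ(r′). Integrating out the right vertices shows that $\mathbf EA_t=\mathbf P(\mathcal E)$. Here 𝓔 is the event that no right vertex with reach in (1, L] has a left neighbour, and $L=e^t$.

We compare 𝓔 with the event 0 ∈ F(1, L).

- Suppose 𝓔 holds and S({0}, 1) is empty. An edge of Γ(1, L] covering 0 would have r′ ≤ 1. Its left endpoint would then lie in the shield. So 0 ∈ F(1, L).
- Suppose 0 ∈ F(1, L) and both S({0}, 1) and S({0}, L) are empty. An edge violating 𝓔 would have both weights greater than L. Since x < r′ ≤ L, its left endpoint would lie in S({0}, L). So 𝓔 holds.

The Harris inequality therefore gives $\mathbf EA_t\asymp e^{-\xi t}$.

Revealing the left vertices in order of distance shows that Y is Markov, with generator
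$$\mathcal Lh(y)=y(1-y)h'(y)+\lambda\int_0^y\big(h(v)-h(y)\big)\,dv.$$
For $h(y)=y^m$ we have $\mathcal Lh-\lambda(1-y)h=-m^2h$. As in Step 3 above,
$$\mathbf E[A_tY_t^m]=e^{-m^2t}\,\mathbf EY_0^m,$$
and so ξ ≤ m².

Next, $Y_{t+u}\le e^uY_t$. Integrating $1-Y_{t+u}$ over $0\le u\le\min(s,\log(1/Y_t))$ gives
$$A_{t+s}\le e^\lambda A_t\max(Y_t,e^{-s})^\lambda\le e^\lambda A_t\big(Y_t^m+e^{-\lambda s}\big).$$
Thus $g(t)=e^{m^2t}\mathbf EA_t$ satisfies
$$g(t+s)\le e^{\lambda+m^2s}+e^{\lambda-ms}g(t).$$
Choosing s with $e^{\lambda-ms}\le1/2$ shows that g is bounded. Hence ξ ≥ m². ∎

## 4. The probability of an uncovered point

In Sections 4 and 5, γ is arbitrary. Put δ = (1−ξ)₊ and

$$q_k=\mathbf P\big(F(1,2^k)\cap[0,2^k]\ne\emptyset\big).$$

By scaling, $q_k$ is the probability that $F(2^{-k},1)$ meets [0, 1]. So it is nonincreasing in k. It is also nonincreasing in λ.

**Proposition 7.** If ξ ≤ 1, then $q_k\asymp\delta+1/(k+1)$. For fixed λ with ξ > 1, we have $q_k\asymp2^{-k(\xi-1)}$.

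*Proof.* Put $\mu=2^{1-\xi}$ and $\sigma_k=\sum_{j=0}^k\mu^{-j}$. Both assertions say that $q_k\asymp1/\sigma_k$.

*Lower bound.* Let $L=2^k$, and let W be the Lebesgue measure of F(1, L) ∩ [0, L]. By (1), $\mathbf EW\ge\mu^k$.

If d = |x − y| ∈ [2, L], the events x ∈ F(1, d/2), y ∈ F(1, d/2) and x ∈ F(d/2, L) are independent. Hence
$$\mathbf P(x,y\in F(1,L))\le C(Ld)^{-\xi}.$$
For d < 2 we use the bound $CL^{-\xi}$. Integrating gives $\mathbf EW^2\le C\mu^{2k}\sigma_k$. Therefore $q_k\ge(\mathbf EW)^2/\mathbf EW^2\ge c/\sigma_k$.

*Upper bound.* First, for every L ≥ 1,

$$\mathbf P\big(F(1,L)\cap[0,1]\ne\emptyset\big)\le e^\lambda p(L).\tag{8}$$

Indeed, the event on the left implies that no edge of Γ(1, L] joins a position below 0 to a position above 1. Independently of this last event, with probability $e^{-\lambda}$ no vertex of Γ has its position in [0, 1]. Together these two events imply 0 ∈ F(1, L).

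Fix r. For j ≤ r, let $N_j$ count the closed dyadic intervals of length $2^j$ in $[0,2^r]$ that meet $F(1,2^r)$. Such an interval meets both $F(1,2^j)$ and $F(2^j,2^r)$, and these sets are independent. By (8), (1) and scaling,

$$\mathbf EN_j\le C\mu^{r-j}q_j.\tag{9}$$

Taking j = 0 gives $q_r\le C\mu^r$. This settles the case ξ > 1.

Now let ξ ≤ 1, so that 1 ≤ μ ≤ 2. The difference $N_i-N_{i+1}$ counts the dyadic intervals I of length $2^{i+1}$ whose two halves both meet $F(1,2^r)$. An interval I is counted if:

- each half meets $F(1,2^i)$;
- its midpoint belongs to $F(2^i,2^r)$;
- the shield $S(I,2^i)$ is empty.

Indeed, the last two conditions imply $I\cap F(1,2^r)=I\cap F(1,2^i)$. All these events are decreasing, so the Harris inequality gives

$$\mathbf E(N_i-N_{i+1})\ge c\mu^{r-i}q_i^2.$$

Sum over j ≤ i < r, compare with (9), and let r → ∞. This yields

$$T_j:=\sum_{i\ge j}\mu^{j-i}q_i^2\le Cq_j.\tag{10}$$

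It follows that
$$\mu^{-1}T_{j+1}=T_j-q_j^2\le T_j(1-cT_j),\qquad\text{so}\qquad\frac{\mu}{T_{j+1}}\ge\frac1{T_j}+c.$$
Since T₀ ≤ C, iteration gives $T_j\le C/\sigma_j$. Monotonicity of q gives $T_j\ge\sigma_jq_{2j}^2$. Hence $q_{2j+1}\le q_{2j}\le C/\sigma_j$. As $\sigma_{2j+1}\le2\sigma_j$, the proof is complete. ∎

## 5. From uncovered points to components

The *span* of a component is the smallest interval containing its positions. Its *width* is the length of its span. Almost surely, the positions of Γ are distinct and locally finite.

### 5.1. Large components

The first lemma rests on the crossing property observed in [4].

**Lemma 8.** Let 𝒞 be a component of an induced subgraph H of Γ. An edge of H outside 𝒞 covers either all or none of the positions of 𝒞.

*Proof.* Otherwise it covers exactly one endpoint of some edge of 𝒞. Label the four endpoints so that x₁ < x₂ < x₃ < x₄. The two edges are then 13 and 24. Since K is increasing, 12 is an edge if w₂ ≥ w₃, and 34 is an edge otherwise. So the two edges lie in the same component, a contradiction. ∎

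For k ≥ 5, let $D_k(x)$ be the event that $F(32,2^k)$ contains two points of $[x-10\cdot2^k,x+10\cdot2^k]$ at distance at least $4\cdot2^k$. This event is decreasing. The cutoff 32 is chosen for use in Section 6.

Divide that interval into 20 pieces of length $2^k$. The two points lie in pieces at distance at least $2\cdot2^k$, and the restrictions of $F(32,2^k)$ to two such pieces are independent. Thus

$$d_k:=\mathbf P(D_k(x))\le400\,q_{k-5}^2\le C(\delta^2+k^{-2}).\tag{11}$$

For ξ > 1, the last inequality follows from monotonicity in λ.

**Lemma 9.** Let k ≥ 5. Suppose an induced subgraph H of Γ has a component with span [a, b], where $4\cdot2^k\le b-a<8\cdot2^k$. Suppose H contains every vertex of $\Gamma(32,2^k]$ within distance $2^{k+1}$ of [a, b]. Then $D_k(x)$ holds for every x within distance $2^k$ of [a, b].

*Proof.* Choose a′ < a so close to a that no vertex of Γ has its position in [a′, a). An edge of $\Gamma(32,2^k]$ covering a′ would belong to H, lie outside the component, and cover a. By Lemma 8 it would cover [a, b]. This is impossible, because its length is less than $2^k$.

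So $a'\in F(32,2^k)$. The same argument applies just to the right of b. ∎

Let $B_\ell=[-2\ell,3\ell]\times(32,\ell]$.

**Lemma 10.** There is δ₀ > 0 such that, for δ ≤ δ₀ and all sufficiently large $\ell=2^r$, the following holds. With probability at least $c\ell^{-C\delta^2}$, the subgraph induced by $B_\ell$ has a component with at least $c\ell^{1-C\delta^2}$ vertices.

If ξ ≥ 1, then Γ almost surely has an infinite component.

*Proof.* By (11), we can choose δ₀ and k₀ ≥ 5 so that $d_k\le1/2$ for all k ≥ k₀. Put $s=4\cdot2^{k_0}$. Call a vertex (x, w) *good* if:

- w ∈ (2s, 4s];
- there is a vertex in [x+s, x+2s] × (2s, 4s];
- none of the events $D_k(x)$ with k₀ ≤ k ≤ r occurs.

The last two conditions are increasing. By the Mecke formula and the Harris inequality, the expected number of good vertices per unit length is at least

$$c\prod_{k=k_0}^r(1-d_k)\ge c\ell^{-C\delta^2}.\tag{12}$$

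A good vertex has a neighbour at distance at least s. By Lemma 9, a good vertex with position in [0, ℓ] therefore lies in a component of width at least ℓ of the subgraph induced by $B_\ell$.

Edges of that subgraph have length less than ℓ. By Lemma 8, its components of width at least ℓ have disjoint spans. So at most two of them meet [0, ℓ].

Let N count the good vertices with position in [0, ℓ]. Then $\mathbf EN\ge c\ell^{1-C\delta^2}$ and $\mathbf EN^2\le C\ell^2$. Some component contains at least N/2 vertices, so the Paley–Zygmund inequality proves the first assertion.

If ξ ≥ 1, then δ = 0 and the product in (12) stays positive for r = ∞. By Lemma 9, a vertex that is good for r = ∞ lies in an infinite component of Γ. Ergodicity under translations finishes the proof. ∎

### 5.2. Confinement

For $\ell=2^k$, let $J_\ell(x)$ be the event that F(1, ℓ) meets both [x−5ℓ, x−4ℓ] and [x+4ℓ, x+5ℓ]. It has probability $q_k^2$ and depends only on the region

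$$\{(x',w):1<w\le\ell,\ 3\ell<|x'-x|<6\ell\}.\tag{13}$$

Also put
$$V_\ell(x)=\{(x',w):w>\ell,\ |x'-x|\le6K(\ell,w)\}.$$
This region has mass 12λ/(1−γ) and contains S([x−5ℓ, x+5ℓ], ℓ).

Say that x is *sealed at scale ℓ* if $J_\ell(x)$ holds and $V_\ell(x)$ is empty. In that case no edge of Γ covers either of the two points supplied by $J_\ell(x)$. So every component of Γ with a position in [x−4ℓ, x+4ℓ] is contained in [x−5ℓ, x+5ℓ] × (1, ℓ].

Fix a power of two Λ with $\Lambda^{1-\gamma}\ge2$, and put $\ell_j=\Lambda^j$.

**Lemma 11.** The probability that x is sealed at none of N given consecutive scales $\ell_j$ is at most $Ce^{-c\delta^2N}$.

*Proof.* We may assume δ > 0. The regions (13) at different scales are disjoint. They are also disjoint from every $V_{\ell_i}(x)$. For i ≥ j the weight ranges differ, and for i < j we have $6K(\ell_i,\ell_j)\le3\ell_j$.

So the events $J_{\ell_j}(x)$ are independent of each other and of the contents of all the regions $V_{\ell_i}(x)$. By Proposition 7, each has probability at least cδ². It remains to show that, except with probability $Ce^{-cN}$, at least cN of the N regions $V_{\ell_j}(x)$ are empty.

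Start by inspecting the first region. After inspecting $V_{\ell_j}(x)$, move to the least index j′ > j for which $\ell_{j'}$ is at least every weight seen so far. The previously inspected part of $V_{\ell_{j'}}(x)$ is empty, and the rest contains a fresh Poisson process.

Conditionally on the past, each inspected region is therefore empty with probability at least $e^{-12\lambda/(1-\gamma)}$. The conditional probability that the next increment of the index exceeds i is at most $C\Lambda^{-i(1-\gamma)}\le C2^{-i}$.

By the exponential Markov inequality, except with probability $Ce^{-cN}$, at least cN inspections take place within the N scales and a fixed positive fraction of the first cN find an empty region. ∎

**Proof of Theorem 3.** If ξ < 1, Lemma 11 shows that 0 is almost surely sealed at arbitrarily large scales. So all components of Γ are finite. If ξ ≥ 1, Lemma 10 gives an infinite component.

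By Lemma 4, ξ(λ) ≥ 1 exactly when $\lambda\ge\lambda_c:=\xi^{-1}(1)$. Propositions 5 and 6 give the two explicit values. ∎

## 6. The finite hyperbolic graph

From now on α = 1, γ = 1/2, λ = ν/π and $M=n/\nu=e^{R/2}$.

### 6.1. Coupling with Γ

For a vertex with polar coordinates (r, θ), put s = (cosh r − 1)/(cosh R − 1). Then s is uniform on (0, 1). Define a graph G\* on the same vertices by the rule

$$M^2ss'\sin^2\frac{\theta-\theta'}2<1.\tag{14}$$

**Lemma 12.** A.a.s., G(n; 1, ν) = G\*.

*Proof.* A.a.s. every vertex has $s\ge n^{-5/4}$, so we consider only such vertices. By the hyperbolic law of cosines, the original adjacency rule is

$$2\sinh r\sinh r'\sin^2\frac{\theta-\theta'}2\le\cosh R-\cosh(r-r').$$

Put $\eta=n^{-2}/\min(s,s')\le n^{-3/4}$. Then sinh r = ½sM²(1 + O(η)), and likewise for r′. The right side equals ½M²(1 + O(η)). So the two rules can disagree only if

$$\Big|\sin\frac{\theta-\theta'}2\Big|=u\,(1+O(\eta)),\qquad u=\frac1{M\sqrt{ss'}}.$$

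If u ≤ 1/2, this has conditional probability O(uη) given s and s′. The expected number of such disagreements is at most
$$Cn^{-1}\int_{n^{-5/4}}^1s^{-3/2}\,ds=O(n^{-3/8}).$$

If u > 1/2, the conditional probability is $O(\sqrt\eta)=O(n^{-3/8})$. The expected number of pairs with u > 1/2 is O(log n). So the expected total number of disagreements tends to 0. ∎

We now work with G\*. Measure θ ∈ (−π, π) from one of four directions spaced π/2 apart, and define the corresponding *chart* by

$$x=M\tan\frac\theta2,\qquad w=\frac{1+x^2/M^2}{s}.$$

The measure n ds dθ/(2π) becomes $\lambda w^{-2}\,dx\,dw$, and (14) becomes |x − x′|² < ww′. So in each chart, the Poissonized G\* is exactly the subgraph of Γ induced by

$$\Omega=\{(x,w):w>1+x^2/M^2\}.$$

This region contains [−5M, 5M] × (32, ∞).

To treat a fixed number of vertices, let
$$\mathcal W=\Omega\cap\{|x|\le5M\text{ or }w\ge M\}.$$
Its mass is $n'=\frac2\pi\arctan(5)\,n+O(\sqrt n)$, which is at most 0.9n for large n. On configurations of k points in 𝒲, the density of the fixed-size law with respect to the Poisson law is

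$$\frac{\mathbf P(\mathrm{Poi}(n-n')=n-k)}{\mathbf P(\mathrm{Poi}(n)=n)}\le C.$$

So an event determined by the vertices in 𝒲 that holds a.a.s. in the Poisson model also holds a.a.s. in the fixed-size model.

Vertices with |x| ≤ 2M and w ≤ M have no neighbours in G\* outside 𝒲. Hence the components consisting entirely of such vertices are determined by 𝒲. We may therefore make all the estimates below in the Poisson model.

We also use a consequence of the Chernoff bound, valid in both models. For any deterministic ℓ ≥ log² n, a.a.s.

$$\text{every interval of length at most }\ell\text{ in }[-3M,3M]\text{ contains at most }C\ell\text{ positions.}\tag{15}$$

In proving Theorem 2 we may assume that ω ≤ log n.

### 6.2. The largest component

**Proof of Theorem 2(a).** By Proposition 5, δ ≍ ε.

*Upper bound.* In a given chart, call a vertex with |x| ≤ M *confined* if its component has all positions within √n of x and all weights at most √n. This property is determined by 𝒲.

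The expected number of vertices with |x| ≤ M and $w>n^{1/4}$ is $O(n^{3/4})$. Any other vertex with |x| ≤ M is confined if x is sealed at some scale $\ell_j\in[n^{1/4},\sqrt n/5]$. There are at least c log n such scales, and adding the vertex does not affect whether x is sealed at them.

By the Mecke formula and Lemma 11, the expected number of unconfined vertices with |x| ≤ M is at most $Cn^{1-c\delta^2}$. We may take c ≤ 1/4.

Every vertex has |x| ≤ M in some chart. By (15), a component containing a confined vertex has size O(√n). Every other component has size at most the total number of unconfined vertices in the four charts. Markov's inequality gives the upper bound.

*Lower bound.* Let C₀ be the constant in the exponents of Lemma 10. If δ is bounded away from 0, the lower bound is trivial for large enough C. So assume δ ≤ δ₀ and C₀δ² ≤ 1/4.

Choose a power of two $\ell\asymp n^{1-C_0\delta^2}/\sqrt\omega$. There are at least $c\sqrt\omega\,n^{C_0\delta^2}$ disjoint translates of $B_\ell$ in [−M, M] × (32, ∞). Independently, each contains the component supplied by Lemma 10 with probability at least $cn^{-C_0\delta^2}$.

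So a.a.s. at least one of them does. Then $L_1\ge c\,n^{1-2C_0\delta^2}/\sqrt\omega$. ∎

**Proof of Theorem 1.** If ν < π√2, Theorem 2(a) gives L₁/n → 0 in probability.

If ν ≥ π√2, it gives L₁ ≥ n/ω a.a.s. for every ω → ∞. So L₁/n does not tend to 0 in probability. By [4], L₁/n converges in probability to the constant ϱ(1, ν), which is therefore positive. ∎

### 6.3. The second largest component

**Proof of Theorem 2(b) and (c).** Fix λ ≥ √2. Put

$$b_n=\begin{cases}n/\log^2n,&\xi=1,\\ n^{1/(2\xi-1)},&\xi>1.\end{cases}$$

By Proposition 7, $n2^{-k}q_k^2\asymp1$ when $2^k\asymp b_n$.

*Upper bound.* Two components cannot interlace. Suppose that x₁ < x₂ < x₃ < x₄, with x₁, x₃ in one component and x₂, x₄ in another. A path from x₁ to x₃ has an edge with exactly one endpoint in (x₂, x₄). That edge covers exactly one of x₂ and x₄, contrary to Lemma 8.

Any two components therefore occupy disjoint arcs of the circle of angles. Hence every component, with at most one exception, lies in a half-circle. In one of the four charts such a component has |θ| ≤ 3π/4, so its span lies in [−5M/2, 5M/2]. It is then also a component of the subgraph induced by 𝒲.

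Apply Lemma 9 to that subgraph, with x ranging over the multiples of $2^k$. The probability that it has a component with span in [−5M/2, 5M/2] and width at least $\sqrt\omega\,b_n$ is at most

$$\sum_{k:\ 2^{k+3}>\sqrt\omega\,b_n}Cn2^{-k}d_k=O(\omega^{-1/2}),$$

by (11) and Proposition 7. By (15), a.a.s. all components but at most one have at most $C\sqrt\omega\,b_n$ vertices.

*Lower bound.* Choose $\ell=2^k\asymp b_n/\sqrt\omega$, and consider the points $x_i=12\ell i$ in [−M, M]. Call i a *candidate* if $J_\ell(x_i)$ holds and the translate of $B_\ell$ by $x_i$ contains a connected subgraph with at least cℓ vertices. Here c is given by Lemma 10 with δ = 0.

All these events depend on disjoint regions, in which weights are at most ℓ. So the indices are candidates independently, each with probability at least $cq_k^2$. Since $nq_k^2/\ell\to\infty$, the number of candidates tends to infinity in probability.

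The indicators that the regions $V_\ell(x_i)$ are empty depend only on weights greater than ℓ. They are therefore independent of the set of candidates. They form a stationary sequence with mean $e^{-24\lambda}$, and by scaling its law does not depend on ℓ.

The covariances of this sequence tend to 0 with distance, since the mass of $V_1(0)\cap V_1(12i)$ does. So the sum of any N of the indicators has variance o(N²), uniformly in the choice of indices. By Chebyshev's inequality, a.a.s. $x_i$ is sealed at scale ℓ for at least two candidates i.

These give two distinct components of G\*, each with at least cℓ vertices. Their positions lie in [−2M, 2M] and their weights are at most M, so the existence of two such components is determined by 𝒲. Thus $L_2\ge c\,b_n/\sqrt\omega$ a.a.s. in both models.

Proposition 5 identifies ξ and gives ξ = 3/2 when ν = 2π. ∎

### Remaining questions

We have not determined the height $\varrho(1,\pi\sqrt2)$ of the jump. For fixed ν < π√2, Theorem 2(a) determines 1 − log L₁/log n up to constant factors, but we have not shown that this quantity converges.
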